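\documentclass[a4paper,11pt]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\qbinom}[3]{\genfrac{[}{]}{0pt}{}{#1}{#2}_{#3}}
\newcommand{\PS}{\mathcal{Q}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sp}{Sp}

\title{The existence of regular systems and large sets in finite classical polar spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

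\begin{abstract}
A design in a finite classical polar space of rank $r$ is a set of $k$-subspaces which covers every $t$-subspace exactly $\lambda$ times. For $k=r$ these are the regular systems, studied since 1965. They are subject to no divisibility condition, but little is known about the indices $\lambda$ that occur.

We prove that for an absolute constant $C$ and $Ct\le k\le r$, the $k$-subspaces of any such space can be partitioned into $t$-designs with arbitrarily prescribed admissible indices, provided that each index is at least $(rq^{t^2})^C\qbinom{k}{t}{q}$. Thus, for fixed $q$ and $t$, the divisibility conditions are sufficient as soon as the blocks outnumber the $t$-subspaces by a polylogarithmic factor. In particular, in large rank there are regular systems of any strength for almost all indices, hemisystems whenever parity allows, and large sets.

\paragraph{Keywords.} Finite classical polar spaces, design theory, regular systems, large sets, geometry of numbers.
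\end{abstract}

\section{Introduction}

A \emph{finite classical polar space} $\PS$ consists of the subspaces of a vector space over $\F_q$ on which a given non-degenerate form vanishes. Its maximal members are the \emph{generators}, and their common dimension $r$ is the \emph{rank}. The kind of form and the order $q$ make up the \emph{type} $Q$.

Sets of generators which cover all subspaces of some dimension $t$ equally often were introduced by Segre \cite{Segre} and are called \emph{regular systems}. They include the spreads, and also the \emph{hemisystems}, which contain exactly half of the generators. Kiermaier, Schmidt and Wassermann \cite{KSW} developed the theory for arbitrary block dimension. A \emph{$t$-$(r,k,\lambda)_Q$ design} is a set of $k$-subspaces of $\PS$, the \emph{blocks}, such that each $t$-subspace of $\PS$ lies in exactly $\lambda$ of them. We call $t$ the \emph{strength} and $\lambda$ the \emph{index}. A \emph{large set} is a partition of all $k$-subspaces into designs with the same parameters.

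The basic problem is to decide which indices occur. For $t=1$, several constructions are given in \cite{CMPS}. For $t=2$, there are examples in rank $3$ due to De Bruyn and Vanhove and to Bamberg and Lansdown (see \cite{Lansdown}), and more than $140$ parameter sets were realized by computer in \cite{KSW}, where the study of large sets is also proposed. Apart from the two families of generators of a hyperbolic quadric, regular systems with $1<t<r$ and $\lambda=1$ have been excluded in almost all cases \cite{SW,XFY}. For general $t$, Wei\ss{} \cite{Weiss} proved that if $k>\frac{21}{2}t$ and $r$ is at least a constant times $k^2$, then there is a design with at most $q^{21rt}$ blocks for some unspecified $\lambda$. Her proof applies the theorem of Kuperberg, Lovett and Peled \cite{KLP}, as was done for subspace designs in \cite{FLV}. It inverts the incidence matrix inside a $(k+t)$-subspace of $\PS$, and so it cannot reach regular systems.

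In this article, we solve the existence problem for designs and for large sets, in all polar spaces and for all block dimensions $Ct\le k\le r$, down to the index
\[
 \lambda^*=(rq^{t^2})^C\qbinom{k}{t}{q}.
\]
Here $C$ is an absolute constant. Theorem~\ref{thm:main} states that every decomposition of the index $\lambda_{\max}$ of the complete design into admissible summands of size at least $\lambda^*$ comes from a partition into designs. In particular, regular systems exist for \emph{every} integer $\lambda$ between $\lambda^*$ and $\lambda_{\max}-\lambda^*$. For fixed $q$ and $t$, the threshold $\lambda^*$ is of order $r^Cq^{tr}$ in this case, while $\lambda_{\max}$ grows like $q^{r^2/2}$. For $k=r-t$, all but $O(r^C)$ admissible indices are covered (Remark~\ref{rem:sharp}).

Section~\ref{sec:prelim} fixes the notation and quotes the results we use. Section~\ref{sec:point} describes a reduction to smaller rank. In Section~\ref{sec:trades}, it is used to show that all trades are generated by small ones (Theorem~\ref{thm:trades}) and that signed designs exist for all admissible parameters (Theorem~\ref{thm:signed}). For sets, results of this kind and their inductive proof go back to Graver and Jurkat \cite{GJ} and Wilson \cite{Wilson}; for vector spaces see \cite{RCS}. The role of short trades is taken from \cite{KLP}. The bound given there, however, involves the sixth power of the number of equations, and its extension to large sets \cite{LRV} assumes that the incidence matrix can be inverted locally. We replace the Fourier analysis of these papers by absorption, in the sense of \cite{RRS,Keevash}. Section~\ref{sec:absorb} shows, by means of the reverse Minkowski theorem \cite{RSD}, that a random sequence of nearly minimal length can correct every small integral error (Theorem~\ref{thm:absorb}). Section~\ref{sec:main} proves the main theorem and draws the consequences, and Section~\ref{sec:outlook} lists some questions.

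\section{Preliminaries}\label{sec:prelim}

Throughout, $q$ is a power of the prime $p$, and $\PS$ is a polar space of rank $r$ and type $Q$ with ambient vector space $V$. Dimensions are vector space dimensions, and $\dim V\le 2r+2$. As in \cite{KSW}, the types $\Omega^+$, $U^+$, $\Sp$, $\Omega$, $U^-$, $\Omega^-$ have the parameter $\epsilon=-1,-\frac12,0,0,\frac12,1$, and $q$ is a square in the two Hermitian cases. For even $q$ we replace $\Omega(q)$ by the isomorphic type $\Sp(q)$, so that the associated sesquilinear form is always non-degenerate. By Witt's theorem \cite{Taylor}, the isometry group $G$ is transitive on the $k$-subspaces of $\PS$. Their number is
\[
 \qbinom{r}{k}{Q}=\qbinom{r}{k}{q}\prod_{i=r-k+1}^{r}(q^{i+\epsilon}+1).
\]
We write $[a]=\qbinom{a}{1}{q}$. The standard estimate $q^{k(a-k)}\le\qbinom{a}{k}{q}\le4q^{k(a-k)}$ gives
\begin{equation}\label{eq:count}
 q^{k(r-1)/2}\le\qbinom{r}{k}{Q}\le 4q^{k(2r+2-k)}.
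\end{equation}

The set of all $k$-subspaces is a $t$-design of index $\lambda_{\max}=\qbinom{r-t}{k-t}{Q}$. In a $t$-$(r,k,\lambda)_Q$ design, each $s$-subspace with $0\le s\le t$ lies in
\[
 \lambda\,\qbinom{r-s}{t-s}{Q}\Big/\qbinom{k-s}{t-s}{q}
\]
blocks \cite{KSW}. The index $\lambda$ is \emph{admissible} if all these numbers are integers. The admissible indices are the multiples of a number $\Delta_\lambda$, which is $1$ for $k=r$. Since $[k][k-1]\cdots[k-t+1]$ is admissible,
\begin{equation}\label{eq:delta}
 \Delta_\lambda\le q^{tk}\le q^{t^2}\qbinom{k}{t}{q}.
\end{equation}

We identify sets with their characteristic functions. For a real function $f$ on the $k$-subspaces of $\PS$, define a function $\partial_sf$ on the $s$-subspaces by $(\partial_sf)(S)=\sum_{K\supseteq S}f(K)$. For $s\le s'\le k$ we have
\begin{equation}\label{eq:comp}
 \partial_s\partial_{s'}f=\qbinom{k-s}{s'-s}{q}\partial_sf .
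\end{equation}
We call $f$ a \emph{$t$-trade} if $\partial_sf=0$ for $0\le s\le t$. For $t\le k$ it suffices that $\partial_tf=0$. Every function is a $(-1)$-trade, and for $t\ge k$ the only $t$-trade is $0$. A \emph{signed design} of index $\lambda$ is an integer-valued $f$ with $\partial_tf=\lambda\one$.

A \emph{section} is a non-degenerate subspace $V'\le V$ such that $V'^\perp$ is an orthogonal sum of hyperbolic lines. It carries a polar space of type $Q$. Let $\tau$ be a function on the $k'$-subspaces of this polar space, and let $Z\le V'^\perp$ be a subspace of $\PS$. The \emph{cone} $Z*\tau$ takes the value $\tau(K')$ on $Z+K'$ and vanishes elsewhere. A subspace lies in $Z+K'$ if and only if it lies in $Z\oplus V'$ and its projection to $V'$ lies in $K'$. Hence a cone over a $t$-trade is a $t$-trade.

A subspace $W\le\R^m$ is \emph{rational} if it is spanned by integer vectors. Its \emph{height} is $\hgt W=\log_2\det(W\cap\Z^m)\ge0$. It is classical that $\hgt W=\hgt W^\perp$ and that (see \cite{Stuhler,Grayson})
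\begin{equation}\label{eq:submod}
 \hgt(W+W')+\hgt(W\cap W')\le\hgt W+\hgt W'.
\end{equation}
The Euclidean norm is written $|\cdot|$, and $\dist$ is the Euclidean distance. Besides the inequalities of Chernoff and Bernstein, we use the following three results.

\begin{theorem}[Regev, Stephens-Davidowitz {\cite[Thm.~1.2]{RSD}}]\label{thm:rsd}
Let $\mathcal L\subset\R^m$ be a lattice all of whose sublattices have determinant at least $1$. Then $\sum_{y\in\mathcal L}e^{-\pi u^2|y|^2}\le\frac32$ for $u\ge10(\log m+2)$.
\end{theorem}

\begin{theorem}[Haxell \cite{Haxell}]\label{thm:haxell}
Let the vertices of a graph be partitioned into classes of size $T$, and let all degrees be at most $T/2$. Then some independent set meets every class.
\end{theorem}

\begin{theorem}[Symmetrization and contraction {\cite[Lemma~6.3, Thm.~4.12]{LT}}]\label{thm:contraction}
Let $\Theta$ be a bounded set of real functions on a finite set. Let $x_1,\dots,x_m$ be independent random elements of that set, and let $\varepsilon_1,\dots,\varepsilon_m$ be independent uniform signs. Then for $\alpha>0$,
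\[
 \E\exp\Big(\alpha\sup_{\theta\in\Theta}\Big|\sum_i\big(|\theta(x_i)|-\E|\theta(x_i)|\big)\Big|\Big)
 \le\E\exp\Big(4\alpha\sup_{\theta\in\Theta}\Big|\sum_i\varepsilon_i\theta(x_i)\Big|\Big).
\]
\end{theorem}

\section{Reduction at a point}\label{sec:point}

Fix two non-collinear points $P,P'$ of $\PS$. We identify $P^\perp/P$ with the section $\langle P,P'\rangle^\perp$ and denote its polar space, of rank $r-1$, by $\bar\PS$. A $k$-subspace $K$ of $\PS$ has the \emph{image} $\bar K=((K\cap P^\perp)+P)/P$ in $\bar\PS$ and is of one of three \emph{kinds}. The $k$-subspaces with a given kind and a given image form a \emph{cell}.
\[
\begin{array}{clcc}
 \text{kind}&\text{condition}&\dim\bar K&\text{size of the cell}\\\hline
 1&P\le K&k-1&1\\
 2&P\not\le K\le P^\perp&k&q^k\\
 3&K\not\le P^\perp&k-1&q^{2r-k+\epsilon}
\end{array}
\]
The cells are the orbits of the unipotent radical $E$ of the stabilizer of $P$ in $G$. Indeed, $E$ fixes $P$ and acts trivially on $P^\perp/P$. It is transitive on the $q^{2r-1+\epsilon}$ points not collinear with $P$, and on the complements of $P$ in any subspace of $\PS$ through $P$. Note that all cell sizes are powers of $p$.

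For a function $f$ on the $k$-subspaces, let $f_i(\bar K)$ be the sum of $f$ over the cell of kind $i$ with image $\bar K$. We call $f_1,f_2,f_3$ the \emph{components} of $f$. For $k=r$, the domain of $f_2$ is empty. An $E$-invariant function is determined by its components, and averaging over $E$ does not change them.

\begin{lemma}\label{lem:components}
For $0\le s\le k$, the components of $\partial_sf$ are
\[
 (\partial_sf)_1=\partial_{s-1}f_1,\qquad
 (\partial_sf)_2=q^s\partial_sf_1+\partial_sf_2+\partial_sf_3,\qquad
 (\partial_sf)_3=q^{k-s}\partial_{s-1}f_3 .
\]
\end{lemma}

\begin{proof}
Fix $K$, and count its $s$-subspaces of a given kind with a given image inside $\bar K$. If $K$ is of kind $1$, there is one of kind $1$, there are $q^s$ of kind $2$, and none of kind $3$. If $K$ is of kind $2$, there is one of kind $2$ and no other. If $K$ is of kind $3$, then $K\cap P^\perp$ is a hyperplane of $K$ which is mapped bijectively onto $\bar K$. So there is none of kind $1$, one of kind $2$, and there are $q^{k-s}$ of kind $3$.
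\end{proof}

This allows us to raise the strength of a trade.

\begin{lemma}\label{lem:lift}
Let $0\le t<k$. Let $g$ and $h$ be $(t-1)$-trades on the $k$-subspaces and on the $(k-1)$-subspaces of $\bar\PS$, respectively. Then the $E$-invariant function $f=\Gamma(g,h)$ with the components
\[
 f_1=-q^{-t}\Big(h+\frac{1}{[k-t]}\partial_{k-1}g\Big),\qquad f_2=g,\qquad f_3=h
\]
is a $t$-trade.
\end{lemma}

\begin{proof}
By \eqref{eq:comp}, $f_1$ is a $(t-1)$-trade and $q^t\partial_tf_1=-\partial_th-\partial_tg$. By Lemma~\ref{lem:components}, all components of the $E$-invariant function $\partial_tf$ vanish.
\end{proof}

\section{Trades and signed designs}\label{sec:trades}

\begin{theorem}\label{thm:trades}
Let $t\ge-1$. The space of $t$-trades on the $k$-subspaces of $\PS$ is spanned by integer-valued $t$-trades $f$ with $\|f\|_1\le c_t:=q^{(t+1)(2t+5)}$.
\end{theorem}

\begin{proof}
Call a $t$-trade \emph{local} if it has the form $Z*\tau$, where $\tau$ is an integer-valued $t$-trade with $\|\tau\|_1\le c_t$ on the $(t+1)$-subspaces of a section of rank at most $2t+2$. We show by induction on $r$ that the span $U$ of the local $t$-trades contains all $t$-trades. For $t=-1$ each single $k$-subspace is local, and for $t\ge k$ there is nothing to prove. So let $0\le t<k\le r$. Note that $c_t=q^{4t+5}c_{t-1}$.

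First, we lift the local $(t-1)$-trades of $\bar\PS$. Let $Z*\tau$ be such a trade, where $\tau\neq0$ is defined on the $t$-subspaces of a section $V'$ of rank at most $2t$.
\begin{itemize}
\item Suppose that the blocks of $Z*\tau$ have dimension $k-1$. Form $\Gamma(0,\tau)$ in the section $V'\perp\langle P,P'\rangle$, whose rank $\rho$ satisfies $t+1\le\rho\le2t+1$. Multiplication by the cell size $q^{2\rho-t-1+\epsilon}$ gives an integer-valued $t$-trade $\tau'$ with $\|\tau'\|_1\le2q^{3t+2}\|\tau\|_1\le c_t$. So $Z*\tau'$ is local. Its second component is $0$, and its third component is a nonzero multiple of $Z*\tau$.
\item Suppose that the blocks have dimension $k$, so that $\dim Z=k-t\ge1$. Write $Z=Z'\oplus P_0$ with a point $P_0$, and choose a hyperbolic line $H\ge P_0$ orthogonal to $Z'$, $V'$ and $\langle P,P'\rangle$. Form $\tau'=q^{t+1}\Gamma(P_0*\tau,0)$ in the section $V'\perp H\perp\langle P,P'\rangle$. It is integer-valued, and $\|\tau'\|_1\le3q^{t+1}\|\tau\|_1\le c_t$. So $Z'*\tau'$ is local. Its third component is $0$, and its second component is a nonzero multiple of $Z*\tau$.
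\end{itemize}

Now let $f$ be an $E$-invariant $t$-trade. By Lemma~\ref{lem:components}, $f_1$ and $f_3$ are $(t-1)$-trades, and hence so is $f_2$. By induction and the two constructions, some $f'\in U$ has $f_2'=f_2$ and $f'_3=f_3$. Since $U$ is $G$-invariant, we may average $f'$ over $E$. Then $f-f'=P*g$, and $g$ is a $t$-trade by Lemma~\ref{lem:components}. By induction, $g$ is a combination of local $t$-trades, and the cones over these are local. Thus $f\in U$.

Finally, suppose that some nonzero $t$-trade is orthogonal to $U$. After applying an element of $G$, it is nonzero on a subspace of kind $1$. Its average over $E$ is then a nonzero $E$-invariant $t$-trade orthogonal to $U$, a contradiction.
\end{proof}

For signed designs, we treat the prime $p$ separately. Fix a maximal chain of subspaces of $\PS$ starting with $P$. Call a rational-valued function \emph{tame} if $r=0$, or if it is $E$-invariant and its components are tame with respect to the induced chain in $\bar\PS$. The tame functions form a vector space containing the constants. By Lemma~\ref{lem:components} and induction, each $\partial_s$ preserves tameness. Hence so does $\Gamma$.

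\begin{lemma}\label{lem:tame}
Let $R=\Z[1/p]$, and let $f$ be a tame function on the $k$-subspaces such that $\partial_sf$ is $R$-valued for $0\le s\le t$. Then $f$ differs by a $t$-trade from a tame $R$-valued function.
\end{lemma}

\begin{proof}
We use induction on $r$. For $t=-1$ take the zero function, and for $t\ge k$ the function $f=\partial_kf$ is itself $R$-valued. Let $0\le t<k$. By Lemma~\ref{lem:components}, $\partial_sf_1$ and $\partial_sf_3$ are $R$-valued for $s\le t-1$, and hence so is $\partial_sf_2$. By induction, there are tame $(t-1)$-trades $g$ and $h$ such that $f_2-g$ and $f_3-h$ are $R$-valued. Subtracting $\Gamma(g,h)$ from $f$, we may assume that $f_2$ and $f_3$ are $R$-valued.

Now the second formula of Lemma~\ref{lem:components} shows that $\partial_sf_1$ is $R$-valued for all $s\le t$. By induction, $f_1-g'$ is $R$-valued for some tame $t$-trade $g'$. So all components of $f-P*g'$ are $R$-valued. As the cell sizes are units in $R$, this function is $R$-valued.
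\end{proof}

\begin{theorem}\label{thm:signed}
Let $0\le t<k\le r$. There is a signed design for every admissible index $\lambda$.
\end{theorem}

\begin{proof}
The constant function $\lambda/\lambda_{\max}$ satisfies the hypothesis of Lemma~\ref{lem:tame}. Clearing denominators gives a signed design of index $p^a\lambda$ for some $a$. There is also a design whose index $\lambda'$ is prime to $p$. Indeed, $\lambda_{\max}\equiv1\pmod p$ unless $Q=\Omega^+(q)$ and $k=r$. In that case, one of the two families of generators has index $\prod_{i=1}^{r-t-1}(q^i+1)$. Finally, $\lambda$ is an integer combination of $p^a\lambda$ and $\lambda'$.
\end{proof}

From now on, let $1\le t<k\le r$. We write $X$ for the set of all $k$-subspaces of $\PS$, call its elements blocks, and put
\[
 n=\#X,\qquad d=\qbinom{r}{t}{Q},\qquad \partial=\partial_t\colon\R^X\to\R^d,\qquad z=rq^{t^2}.
\]
A \emph{switch} for a block $x$ is a pair $(A,A')$ of disjoint subsets of $X$ with $\partial A'-\partial A=\partial x$. Its \emph{support} is $A\cup A'$. We need small switches whose supports are well spread out.

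\begin{lemma}\label{lem:switch}
For every positive integer $a$ there is a constant $C_a$ such that the following holds for $k\ge C_at$. There are an integer $b\le z^{C_a}$ and, for each $x\in X$, a list of switches for $x$ with supports of size at most $b$. All lists have the same length $T$, and the proportion $\pi(x,y)$ of switches in the list of $x$ whose support contains $y$ satisfies
\[
 \pi(x,y)\le(bz)^{-a}\qquad\text{and}\qquad\sum_{x\in X}\pi(x,y)\le b .
\]
\end{lemma}

\begin{proof}
Put $a'=48(a+1)$, $C_a=11(a'+1)$ and $\rho=\lceil a't+t^{-1}\log_qr\rceil$. Then $\rho\le r$ and $z\le q^{t\rho}\le z^{a'+1}$. Let $k'=\min(k,\rho)\ge a't$. Choose a section $V'$ of rank $\rho$ and a subspace $Z\le V'^\perp$ of $\PS$ of dimension $k-k'$. Let $X'$ be the set of $k'$-subspaces of the polar space on $V'$. Put $n'=\#X'$, $d'=\qbinom{\rho}{t}{Q}$ and $b=4d'\lceil\log_2n'\rceil$. By \eqref{eq:count}, $b\le q^{11t\rho}\le z^{C_a}$ and $n'\ge q^{a't\rho/4}$. Therefore
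\[
 2b/n'\le q^{-12at\rho}\le(bz)^{-a}.
\]

Let $M\subseteq X'$ have size $b$. Call an element of $M$ \emph{free} if it lies in the support of some $\{0,\pm1\}$-valued $t$-trade supported on $M$. Distinct sets of non-free elements have distinct images under $\partial_t$, and there are at most $(b+1)^{d'}\le2^{b/2}$ images. So at least half of the elements of $M$ are free. By transitivity, a fixed $x'\in X'$ is free in at least half of the $b$-sets $M$ containing it.

For each of these sets choose a corresponding trade $\tau$ with $\tau(x')=1$. The cone $Z*\tau$ yields a switch for $x_0=Z+x'$: let $A$ consist of the blocks other than $x_0$ with value $1$, and $A'$ of those with value $-1$. Any given block lies in the support of at most a proportion $2b/n'$ of these switches. The list of $x$ consists of their images under all elements of $G$ that map $x_0$ to $x$. Then $\pi$ is $G$-invariant and at most $2b/n'$. Its row sums are at most $b$, and by transitivity its column sums equal its row sums.
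\end{proof}

\section{Absorbing sequences}\label{sec:absorb}

We put
\[
 \ell=\lceil\log_2n\rceil,\qquad c=q^{14t^2}\ge c_t,\qquad L=100c\ell^2,\qquad\Lambda=\partial(\Z^X).
\]
For a sequence $S=(x_1,\dots,x_m)$ of blocks, let $\partial_S\colon\R^m\to\R^d$ be the map $w\mapsto\sum_iw_i\partial x_i$, and let $\K_S$ be its kernel. When $S$ is extended, we pad vectors with zeros. A \emph{random sequence} consists of independent, uniformly distributed blocks.

Our aim is to write every small element of $\Lambda$ as $\partial_Sw$ with a small integer vector $w$, where $S$ is only slightly longer than $d$. The difficulty is that $S$ will usually not support any of the trades of Theorem~\ref{thm:trades}. We therefore measure $\K_S$ by determinants rather than by short vectors. The following notion comes from the canonical filtration of a lattice \cite{Stuhler,Grayson}.

\begin{definition}
Let $\beta\ge1$. A rational subspace $W$ is \emph{$\beta$-fine} if
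\[
 \hgt W-\hgt W'\le(\dim W-\dim W')\log_2\beta
\]
for all rational subspaces $W'\le W$.
\end{definition}

\begin{lemma}\label{lem:fine}
Let $W$ be $\beta$-fine.
\begin{enumerate}[(a)]
\item If $W_1$ is $\beta$-fine, then so is $W+W_1$.
\item If $u$ is an integer vector with $\dist(u,W)\le\beta$, then $W+\R u$ is $\beta$-fine.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W^+$ be the space in question and let $W'\le W^+$ be rational. It suffices to check the required inequality for the two steps of the chain $W'\le W'+W\le W^+$. For the first, \eqref{eq:submod} gives $\hgt(W'+W)-\hgt W'\le\hgt W-\hgt(W\cap W')$, and the differences of the dimensions on both sides agree. In (a), the second step is treated in the same way, with $W_1$ in place of $W$. In (b), the second step is either trivial or equal to $W<W+\R u$, where the determinant grows at most by the factor $\dist(u,W)$.
\end{proof}

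We say that $S$ \emph{reaches} the block $x$ if there are an integer vector $w$ and a $4$-fine subspace $W\le\K_S$ with
\[
 \partial_Sw=\partial x\qquad\text{and}\qquad\dist(w,W)\le2 .
\]
This property is preserved when $S$ is extended or reordered, and when an element of $G$ is applied to both $S$ and $x$.

\begin{lemma}\label{lem:reach}
Let $10d\ell^2\le m\le n$. A random sequence of length $m$ reaches all blocks with probability at least $1-n^{-4}$.
\end{lemma}

\begin{proof}
For a sequence $S$ of length $i\le n$ and a rational subspace $W\le\K_S$, put
\[
 \Phi(S,W)=\hgt W+i-\dim W,\qquad\Phi(S)=\min_W\Phi(S,W).
\]
The space $\K_S^\perp$ has a basis of at most $d$ vectors with entries in $\{0,1\}$. By Hadamard's inequality,
\[
 0\le\Phi(S)\le\Phi(S,\K_S)\le\tfrac12d\ell+d\le d\ell .
\]

Let $S^+$ arise from $S$ by appending $x$. We claim that $\Phi(S^+)\ge\Phi(S)$, and that $S$ reaches $x$ if $\Phi(S^+)<\Phi(S)+1$. Let $W^+$ attain the minimum for $S^+$, and put $W=W^+\cap\R^i\le\K_S$. If $W=W^+$, then $\Phi(S^+)=\Phi(S,W)+1\ge\Phi(S)+1$. Otherwise $W^+\cap\Z^{i+1}=(W\cap\Z^i)\oplus\Z u$, where the last coordinate of $u$ is a nonzero integer. Then
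\[
 \Phi(S^+)-\Phi(S)=\big(\Phi(S,W)-\Phi(S)\big)+\log_2\dist(u,W),
\]
and both summands are non-negative. Suppose that their sum is less than $1$. Then $\dist(u,W)<2$, so we may assume $u=(w,-1)$. It follows that $\partial_Sw=\partial x$ and $\dist(w,W)<2$. Moreover, every proper rational subspace $W'<W$ satisfies $\Phi(S,W)<\Phi(S,W')+1$, that is,
\[
 \hgt W-\hgt W'<\dim W-\dim W'+1\le2(\dim W-\dim W').
\]
So $W$ is $4$-fine, and the claim is proved.

Let $p_i$ be the probability that a random sequence of length $i$ does not reach a given block. By transitivity, $p_i$ does not depend on the block, and it is non-increasing in $i$. By the claim, appending a random block increases the expectation of $\Phi$ by at least $p_i$. Hence $\sum_{i<2d\ell}p_i\le d\ell$, and so $p_{2d\ell}\le\frac12$. A random sequence of length $m$ contains $5\ell$ independent segments of length $2d\ell$. The probability that it fails to reach some block is thus at most $n2^{-5\ell}\le n^{-4}$.
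\end{proof}

\begin{lemma}\label{lem:cover}
Let $S$ be a sequence of length $m\le n$ which reaches all blocks. Then $\partial_S(\Z^m)=\Lambda$, and every coset $u+(\K_S\cap\Z^m)$ with $u\in\K_S$ contains a vector $y$ with $\|y\|_\infty\le60c\ell^{3/2}$.
\end{lemma}

\begin{proof}
For each block $x$ choose $w_x$ and $W_x$ as in the definition. The vectors $w_x$ prove the first statement. By Lemma~\ref{lem:fine}(a), $W=\sum_xW_x$ is $4$-fine.

Let $e_1,\dots,e_m$ be the unit vectors. For $\kappa\in\K_S$, the function $f=\sum_i\kappa_ix_i$ on $X$ is a $t$-trade, and
\[
 \kappa=\sum_i\kappa_i(e_i-w_{x_i})+\sum_{x\in X}f(x)w_x .
\]
Thus $\K_S$ is spanned by the vectors $e_i-w_{x_i}$ and the vectors $\sum_xf(x)w_x$, where $f$ runs over the trades of Theorem~\ref{thm:trades}. All of these are integer vectors in $\K_S$ at distance at most $2c$ from $W$. Adjoining them one at a time, we see from Lemma~\ref{lem:fine}(b) that $\K_S$ is $2c$-fine.

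Let $\mathcal L=\K_S\cap\Z^m$, and let $\mathcal L^*\subset\K_S$ be its dual. A primitive sublattice $\mathcal M\le\mathcal L^*$ of rank $j$ has the determinant $\det(\mathcal L\cap\mathcal M^\perp)/\det\mathcal L\ge(2c)^{-j}$. So Theorem~\ref{thm:rsd} applies to $2c\mathcal L^*$. With $\sigma=20c(\ell+2)$, it gives $\sum_{\xi\in\mathcal L^*}e^{-\pi\sigma^2|\xi|^2}\le\frac32$. By Poisson summation, the values
\[
 \varrho(u)=\sum_{y\in u+\mathcal L}e^{-\pi|y|^2/\sigma^2}\qquad(u\in\K_S)
\]
differ from each other by a factor of at most $3$.

Choose $y\in u+\mathcal L$ at random, with probability proportional to $e^{-\pi|y|^2/\sigma^2}$. For $v\in\K_S$,
\[
 \E\,e^{2\pi\langle v,y\rangle/\sigma^2}=e^{\pi|v|^2/\sigma^2}\,\frac{\varrho(u-v)}{\varrho(u)}\le3e^{\pi|v|^2/\sigma^2}.
\]
Take for $v$ the orthogonal projection of $\pm\sigma\sqrt\ell\,e_i$ to $\K_S$. Markov's inequality shows that $|y_i|>\sigma\sqrt\ell$ has probability at most $6e^{-\pi\ell}<1/m$. So some $y$ satisfies $\|y\|_\infty\le\sigma\sqrt\ell\le60c\ell^{3/2}$.
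\end{proof}

It remains to find small real solutions. We equip $\partial(\R^X)$ with the norm
\[
 \|v\|=\min\{\|f\|_\infty : \partial f=v\}.
\]
Its unit ball is $\mathcal B=\partial([-1,1]^X)$. Let $\Pi$ be the orthogonal projection of $\R^X$ onto the row space of $\partial$. It commutes with $G$, so its diagonal is constant. Hence
\begin{equation}\label{eq:proj}
 \sum_{y\in X}\Pi(x,y)^2=\Pi(x,x)\le\frac dn\qquad\text{and}\qquad|\Pi(x,y)|\le\frac dn .
\end{equation}
The next lemma is a standard embedding argument for subspaces of $L_1$, compare \cite{Talagrand}.

\begin{lemma}\label{lem:zonotope}
Let $m\ge2000d\ell$. With probability at least $1-n^{-4}$, a random sequence $S$ of length $m$ satisfies
\[
 \frac{m}{2n}\,\mathcal B\subseteq\partial_S([-1,1]^m)\subseteq\frac{3m}{2n}\,\mathcal B .
\]
\end{lemma}

\begin{proof}
Let $\Theta$ be the set of all $\theta$ in the row space of $\partial$ with $\|\theta\|_1=n$. Comparing support functions, we have to show that $Y=\sup_{\theta\in\Theta}\big|\sum_i|\theta(x_i)|-m\big|$ is at most $m/2$. For $\theta\in\Theta$ we have $\theta=\Pi\theta$, and so
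\[
 \Big|\sum_i\varepsilon_i\theta(x_i)\Big|\le\max_{x\in X}\Big|\sum_i\varepsilon_i\,n\Pi(x,x_i)\Big| .
\]
For fixed $x$, the summands $\xi_i$ on the right are independent with mean $0$. By \eqref{eq:proj}, $|\xi_i|\le d$ and $\E\xi_i^2\le d$. For $\alpha=1/(64d)$, this implies $\E e^{\pm4\alpha\xi_i}\le e^{16\alpha^2d}$. By Theorem~\ref{thm:contraction}, $\E e^{\alpha Y}\le2ne^{m/(256d)}$. Thus $Y>m/2$ has probability at most $2ne^{-m/(256d)}\le n^{-4}$.
\end{proof}

\begin{theorem}\label{thm:absorb}
Let $2000d\ell^2\le m\le n$ and $\gamma=m/n$.
\begin{enumerate}[(a)]
\item For every $v\in\partial(\R^X)$ there is a $v'\in\Lambda$ with $\|v-v'\|\le\gamma$.
\item With probability at least $1-2n^{-4}$, a random sequence $S$ of length $m$ is \emph{absorbing}, which means that every $v\in\Lambda$ with $\|v\|\le12\ell\gamma$ equals $\partial_Sw$ for some $w\in\Z^m$ with $\|w\|_\infty\le L$.
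\end{enumerate}
\end{theorem}

\begin{proof}
Let $S$ satisfy the conclusions of Lemmas~\ref{lem:reach} and~\ref{lem:zonotope}. For (a), write $v=\partial_Sw$ with a real vector $w$, and round each coordinate to a nearest integer. This changes $v$ by at most $\frac34\gamma$.

For (b), Lemma~\ref{lem:zonotope} gives a real vector $w'$ with $\partial_Sw'=v$ and $\|w'\|_\infty\le24\ell$. Lemma~\ref{lem:cover} gives an integer vector $w''$ with $\partial_Sw''=v$, and also a small vector $y$ in $w''-w'+(\K_S\cap\Z^m)$. Then $w=w'+y$ is an integer solution with $\|w\|_\infty\le24\ell+60c\ell^{3/2}\le L$.
\end{proof}

\section{Large sets and regular systems}\label{sec:main}

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $\PS$ be a finite classical polar space of rank $r$ and type $Q$ over $\F_q$, let $t\ge1$ and $Ct\le k\le r$, and put
\[
 \lambda^*=(rq^{t^2})^C\qbinom{k}{t}{q}.
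\]
Let $\lambda^{(1)},\dots,\lambda^{(N)}\ge\lambda^*$ be admissible indices with sum $\lambda_{\max}$. Then the set of all $k$-subspaces of $\PS$ can be partitioned into sets $D_1,\dots,D_N$ such that $D_j$ is a $t$-$(r,k,\lambda^{(j)})_Q$ design.
\end{theorem}

\begin{proof}
By \eqref{eq:count}, $\ell$ and $L$ are bounded by absolute powers of $z$. So there is an absolute constant $a$ with $12L\ell\le z^a$. We take $C\ge C_a$ and fix $b$, $T$ and $\pi$ as in Lemma~\ref{lem:switch}. Then
\begin{equation}\label{eq:spread}
 \pi(x,y)\le\frac{1}{12Lb\ell},
\end{equation}
and $b$ is also bounded by an absolute power of $z$. The constant $C$ is chosen last, large enough for the estimates below.

\emph{Step 1: Refining the indices.}
Let $\lambda'$ be the least admissible index which is at least $z^{-2}\lambda^*$. By \eqref{eq:delta}, $2\lambda'\le\lambda^*$, so that $a_j=\lfloor\lambda^{(j)}/(2\lambda')\rfloor\ge1$. For every integer $a'_j\in[a_j,2a_j]$ we have $a'_j\lambda'\le\lambda^{(j)}\le4a'_j\lambda'$. Hence $\lambda^{(j)}$ is a sum of $a'_j$ admissible indices in $[\lambda',4\lambda']$. The $a_j'$ can be chosen such that their sum is a power of $2$.

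A disjoint union of designs is a design. We may therefore assume that all indices lie in $[\lambda',4\lambda']$ and that $N=2^\nu$ with $1\le\nu\le\ell$. We regard the labels $j$ as the vertices of the cube $\{0,1\}^\nu$ and call them \emph{colors}. Put
\[
 \mu_j=\frac{\lambda^{(j)}}{\lambda_{\max}},\qquad\mu=\min_j\mu_j,\qquad B=\mu n,\qquad m=\Big\lfloor\frac{B}{100Lb^2\ell}\Big\rfloor,\qquad\gamma=\frac mn .
\]
Then $\mu_j\le4\mu$. Double counting gives $n\qbinom{k}{t}{q}=d\lambda_{\max}$, so $B\ge z^{C-2}d$. In particular, $2000d\ell^2\le m\le n$ for large $C$.

\emph{Step 2: Planting switches.}
Let $x_1,\dots,x_F$ be a random sequence of length $F=\lfloor n/(24Lb^2)\rfloor$. For each block $y$, the sum $\sum_i\pi(x_i,y)$ has expectation at most $1/(24Lb)$. By \eqref{eq:spread} and Chernoff's bound, it exceeds $1/(4Lb)$ with probability at most $2^{-3\ell}$. So with probability at least $1-n^{-2}$,
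\begin{equation}\label{eq:load}
 \sum_{i=1}^F\pi(x_i,y)\le\frac1{4Lb}\qquad\text{for all }y\in X .
\end{equation}

Assume \eqref{eq:load}. Form a graph whose vertex classes are $2L$ copies of the list of $x_i$, for each $i$. Two switches in different classes are adjacent if their supports meet. Every degree is at most $b\cdot2LT/(4Lb)=T/2$. By Theorem~\ref{thm:haxell}, we can choose $2L$ switches for each $x_i$ such that all $2LF$ supports are pairwise disjoint. We fix such a choice, depending only on $x_1,\dots,x_F$.

The union of the supports chosen for $x_i$ is the $i$-th \emph{station}. Its \emph{first part} consists of the sets $A$ of the first $L$ switches and the sets $A'$ of the other $L$ switches. The remaining blocks form its \emph{second part}.

\emph{Step 3: A random coloring.}
To each $i\le F$ assign an ordered pair $(j,j')$ of colors, independently of each other and of $x_1,\dots,x_F$. A pair of adjacent vertices of the cube has probability $\mu/\nu$, the pair $(j,j)$ has probability $\mu_j-\mu$, and other pairs do not occur. The first part of the $i$-th station gets the color $j$, and its second part gets the color $j'$. Each block outside the stations independently gets the color $j$ with probability $\mu_j$. Let $D_j$ be the set of blocks of color $j$. Given the stations, every block lies in $D_j$ with probability exactly $\mu_j$.

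Fix an ordered pair of adjacent colors. The expected number of indices $i$ assigned to it is $F\mu/\nu\ge2m$. So there are at least $m$ of them, except with probability $e^{-m/4}$. Given the assignment, the blocks $x_i$ of the first $m$ such indices form a random sequence. By Theorem~\ref{thm:absorb}(b) and a union bound, with probability at least $1-n^{-2}$ all ordered pairs of adjacent colors receive an absorbing sequence in this way.

Next, we estimate the errors
\[
 v_j=\partial D_j-\lambda^{(j)}\one=\partial\,\Pi(D_j-\mu_j\one).
\]
By Theorem~\ref{thm:signed} they lie in $\Lambda$, and clearly $\sum_jv_j=0$. Condition on a sequence $x_1,\dots,x_F$ satisfying \eqref{eq:load}, and fix $j$ and $x\in X$. The value $(\Pi D_j)(x)$ is a sum of independent terms, one for each station and one for each remaining block. Each term involves at most $s=2Lb$ blocks, so its absolute value is at most $sd/n$ by \eqref{eq:proj}. By the Cauchy--Schwarz inequality, the sum of the variances is at most
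\[
 s\mu_j\sum_y\Pi(x,y)^2\le\frac{4sBd}{n^2}.
\]
By Bernstein's inequality, $(\Pi D_j)(x)$ deviates from its mean $\mu_j(\Pi\one)(x)$ by more than $\gamma$ with probability at most
\[
 2\exp\Big(-\frac{m^2}{10sBd}\Big)\le2\exp\Big(-\frac{z^{C-2}}{10^6L^3b^5\ell^2}\Big)\le2n^{-4},
\]
provided that $C$ is large. There are at most $n^2$ pairs $(j,x)$.

Altogether, we can fix an outcome in which \eqref{eq:load} holds, each ordered pair of adjacent colors has its absorbing sequence, and $\|v_j\|\le\gamma$ for all $j$.

\emph{Step 4: Moving the errors along the cube.}
Consider a station with the colors $(j,j')$. Exchanging the colors of $A$ and $A'$ in one of its first $L$ switches adds $\partial x_i$ to $v_j$ and subtracts it from $v_{j'}$. For the other $L$ switches the effect is the opposite. By the absorbing property, we can therefore transfer any $u\in\Lambda$ with $\|u\|\le12\ell\gamma$ along an edge of the cube. Different edges use different stations. It remains to cancel all errors by one such transfer per edge.

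For a family $v=(v_j)_j$, let $M_iv$ arise by replacing $v_j$ with its mean over all colors which share the first $i$ coordinates with $j$. Then $M_0v=0$, and $M_\nu$ is the identity. Starting from $v^{(0)}=v$, we construct families $v^{(i)}$ in $\Lambda$ with $M_iv^{(i)}=0$.

Given $v^{(i-1)}$, consider a subcube on which the first $i-1$ coordinates are fixed, and split it into halves $I$ and $I'$ according to the $i$-th coordinate. The sums of $v^{(i-1)}$ over the halves are $u$ and $-u$ for some $u\in\Lambda$. By Theorem~\ref{thm:absorb}(a), we can approximate the points $0,u/\#I,2u/\#I,\dots,u$ within distance $\gamma$ by points of $\Lambda$, keeping the two ends. Taking differences gives
\[
 u=\sum_{j\in I}u_j\qquad\text{with }u_j\in\Lambda\text{ and }\|u_j-u/\#I\|\le2\gamma .
\]
Transfer $u_j$ from $j$ to its neighbor in $I'$. Doing this in all such subcubes, we obtain
\[
 v^{(i)}=(1-M_i)v^{(i-1)}+e^{(i)}\qquad\text{with }M_ie^{(i)}=0\text{ and }\|e^{(i)}_j\|\le2\gamma .
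\]
Since $(1-M_i)(1-M_{i'})=1-M_i$ for $i'\le i$, induction gives
\[
 v^{(i)}=(1-M_i)\big(v+e^{(1)}+\dots+e^{(i)}\big).
\]
Hence $\|v^{(i)}_j\|\le2(2\nu+1)\gamma\le6\ell\gamma$. Each transferred vector is a difference $v_j^{(i-1)}-v_j^{(i)}$, so its norm is at most $12\ell\gamma$. Thus all transfers can be carried out. Finally $v^{(\nu)}=0$, which says that the resulting color classes are designs with the prescribed indices.
\end{proof}

Taking $N=2$, or taking all indices equal, we get the following.

\begin{corollary}\label{cor:designs}
Let $t\ge1$ and $Ct\le k\le r$.
\begin{enumerate}[(a)]
\item For $\lambda^*\le\lambda\le\lambda_{\max}-\lambda^*$, a $t$-$(r,k,\lambda)_Q$ design exists if and only if $\lambda$ is admissible.
\item For $N\le\lambda_{\max}/\lambda^*$, a large set consisting of $N$ designs exists if and only if $N$ divides $\lambda_{\max}/\Delta_\lambda$.
\end{enumerate}
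\end{corollary}

These ranges are wide. Let $k\ge C't$, where $C'$ is a sufficiently large absolute constant. Then \eqref{eq:count} gives $\lambda_{\max}\ge q^{2kr/5}$, while
\[
 \log_q\lambda^*\le C\log_2r+Ct^2+tk+2\le kr/5 .
\]
So $\lambda^*\le\sqrt{\lambda_{\max}}$, and only a proportion $O(q^{-kr/5})$ of the admissible indices is left undecided. For regular systems, all indices are admissible and $\lambda_{\max}=\prod_{i=1}^{r-t}(q^{i+\epsilon}+1)$. This yields the following result.

\begin{corollary}\label{cor:regular}
Let $t\ge1$ and $r\ge C't$. In every finite classical polar space of rank $r$, the following holds.
\begin{enumerate}[(a)]
\item There is a regular system of strength $t$ and index $\lambda$ for every integer $\lambda$ with
\[
 \min(\lambda,\lambda_{\max}-\lambda)\ge4r^Cq^{tr+Ct^2}.
\]
\item There is a hemisystem of strength $t$ if and only if $q$ is odd or the space is hyperbolic.
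\item For every divisor $N\le\sqrt{\lambda_{\max}}$ of $\lambda_{\max}$, the generators can be partitioned into $N$ regular systems of strength $t$ and equal index.
\end{enumerate}
\end{corollary}

\begin{remark}\label{rem:sharp}
A design of index $\lambda^*$ has $(rq^{t^2})^C$ times as many blocks as there are $t$-subspaces. For some block dimensions, divisibility alone forces nearly this size. Let $k=r-t$. The number of blocks of a design of index $\lambda$ is
\[
 \lambda\prod_{j=0}^{t-1}(q^{r-j}-1)(q^{r-j+\epsilon}+1)\Big/\prod_{i=0}^{t-1}(q^{k-i}-1).
\]
The greatest common divisor of $q^{k-i}-1$ and $(q^{r-j}-1)(q^{r-j+\epsilon}+1)$ divides $(q^{t+i-j}-1)(q^{t+i-j+\epsilon}+1)\le q^{4t}$. It follows that $\Delta_\lambda\ge q^{-4t^3}\qbinom{k}{t}{q}$. So for fixed $q$ and $t$, the threshold $\lambda^*$ exceeds the least positive admissible index only by a factor $O(r^C)$, and Corollary~\ref{cor:designs} realizes all but $O(r^C)$ admissible indices.
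\end{remark}

\section{Open questions and future work}\label{sec:outlook}

Theorem~\ref{thm:main} says nothing about indices below $\lambda^*$. In particular, it does not decide the existence of spreads of quadrics of odd order, or the cases of Steiner systems left in \cite{SW,XFY}. Our method needs more blocks than equations, so these questions call for different ideas. For fixed $q$ and $t\ge2$, we do not know whether the least index of a nonempty regular system stays bounded as the rank grows.

We have made no attempt to optimize $C$ and $C'$. The factor $q^{Ct^2}$ and the condition $k\ge Ct$ come from the sizes of the trades and switches in Section~\ref{sec:trades}. It would be interesting to find the largest ratio $t/r$ for which almost all indices of regular systems are realizable.

Finally, the proof is probabilistic. An explicit construction of regular systems for a whole interval of indices would be of interest, and so would a version of Theorem~\ref{thm:main} with a prescribed group of automorphisms.

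\end{document}
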